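\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathfrak i}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ind}{\operatorname{ind}}

\title{Invertible Phases of Spin Systems Away from the Prime Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare the invertible phases of bosonic and fermionic lattice systems with finite-dimensional sites. No symmetry is imposed, and phases are defined by evolution under arbitrary rapidly decaying interactions. We prove that in every spatial dimension the two groups of phases become isomorphic after inverting $2$. We deduce that spin systems have nontrivial invertible phases in every dimension $d=4k-2$: their group surjects onto a cyclic group whose order is the odd part of the denominator of $B_{2k}/4k$. The Witt groups of invertible stabilizer codes vanish in these dimensions.
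\end{abstract}

\section{Introduction}

A state of a quantum lattice system is invertible if it can be disentangled after stacking with a second state. Kitaev conjectured that the phases of such states are the homotopy groups of a spectrum \cite{Kit13}, and the cobordism conjecture predicts these groups \cite{Kap,KTTW,FH}. The group is trivial for spin chains \cite{KSY}, and Kubota has constructed a model of the spectrum \cite{Kub}. Its groups in two or more dimensions are unknown. Geiko and Shuklin \cite{GS} computed the analogous groups $\operatorname{ISC}_d$ for invertible stabilizer codes and left open their relation to the general problem. Those groups are $2$-primary and vanish unless $d\equiv0,3 \pmod 4$. Here we study the classification away from the prime $2$, with no stabilizer assumption.

Let $\Inv^b_d$ and $\Inv^f_d$ be the groups of invertible phases of spin systems and of fermionic systems on $\Z^d$ (Definition \ref{def:phase}). Allowing fermionic ancillas gives a homomorphism $F:\Inv^b_d\to\Inv^f_d$.

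\begin{theorem}\label{thm:A}
For every $d\geqslant1$, the map $F$ induces an isomorphism
\begin{equation}
\Inv^b_d\otimes\,\Z[\tfrac12]\;\cong\;\Inv^f_d\otimes\,\Z[\tfrac12].
\end{equation}
\end{theorem}

Thus every fermionic invertible phase has a $2^a$-fold multiple realized by a spin system. Likewise, a spin phase that fermionic ancillas make trivial has order a power of two. For $d=4k-2$, let $j_d$ be the odd part of the denominator of $B_{2k}/4k$, where $B_{2k}$ is the Bernoulli number:
\begin{equation}
\begin{array}{c|cccccc}
d&2&6&10&14&18&22\\ \hline
j_d&3&15&63&15&33&4095
\end{array}
\end{equation}
Every $j_d$ is divisible by $3$.

\begin{theorem}\label{thm:B}
For every $d=4k-2$ with $k\geqslant1$, there is a surjective homomorphism $\Inv^b_d\to\Z/j_d$.
\end{theorem}

To our knowledge, no spin system in $d>2$ has previously been proved to lie in a nontrivial invertible phase without symmetry.

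To prove Theorem \ref{thm:A}, we couple the fermions to a $\Z/2$ gauge field, which turns them into a spin system. The difficulty is that a general state, unlike a free one, comes with no prescription for inserting flux. We construct such a prescription for a stack of $2^a$ copies by obstruction theory over $K(\Z/2,2)$. A perturbation argument makes it exact, and averaging over the gauge group removes the remaining Berry phase. For Theorem \ref{thm:B}, we twist many copies of a state by permutations and evaluate a higher Berry class. On Chern insulators the result is Adams' $e$-invariant.

The idea of detecting a phase by permuting copies is due to Sopenko, who used it to construct indices in $d=2$ \cite{Sop,Sop2}. Jones, Sopenko and Thorngren constructed nontrivial invertible states in $d=2$ with infinite-dimensional sites \cite{JST}. Yang \cite{Yang} and Kwan, Long and Haah \cite{KLH} proved that certain three-dimensional quantum cellular automata are not circuits; those results concern automata and strict locality. Higher Berry classes were introduced in \cite{KSp,KS}, and our treatment of pumps and families follows \cite{Kit13,Kub}. The gauging of fermion parity follows \cite{Kit06,CK}. Fidkowski and Hastings \cite{FHa} studied the flux-dependent phase produced by a chiral pump, and Lemma \ref{lem:dyadic} removes phases of this kind.

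Our results say nothing about the prime $2$. In particular, the conjecture of \cite{GS} that the nonzero element of $\operatorname{ISC}_4$ is a nontrivial phase remains open.

\subsection*{Organization of the paper}
We define interactions and phases in \S\ref{sec:def}. In \S\ref{sec:pert} we prove a perturbation result and use it to define the boundary of a loop. Theorem \ref{thm:A} is proved in \S\ref{sec:bos}. We construct the higher Berry class in \S\ref{sec:berry} and prove Theorem \ref{thm:B} in \S\ref{sec:index}.

\section{Interactions and phases}\label{sec:def}

This section fixes the framework and recalls the locality estimates that we use.

\subsection{Lattice systems}
A \emph{system} on $\Z^D$ assigns to each site $y$ a $\Z/2$-graded Hilbert space $V_y$ with an even unit \emph{reference vector}. The dimensions of the $V_y$ are bounded. It is a \emph{spin system}, or \emph{bosonic}, if every $V_y$ is purely even. Observables form the graded tensor product of the algebras $\operatorname{End}V_y$, and all states considered are even.

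Let $\omega_0$ be the reference product state and $\Omega$ its GNS vector. Let $n_y$ be the projection onto the orthogonal complement of the reference vector at $y$. We put $N=\sum_yn_y$ and $N_B=\sum_{y\in B}n_y$. Distances are measured in the $\ell^\infty$ metric.

An \emph{interaction} is a family $\Phi=(\Phi_B)$ of even self-adjoint operators, indexed by finite boxes $B$, with $\Phi_B$ supported in $B$. For $A\subset\Z^D$, let $\I_A$ be the Fr\'echet space of interactions for which
\begin{equation}
\|\Phi\|_{m,A}=\sup_B\,(1+\diam B+\operatorname{dist}(B,A))^m\|\Phi_B\|<\infty\qquad\text{for all }m.
\end{equation}
We write $\I=\I_{\Z^D}$ and $\delta_\Phi=i\sum_B[\Phi_B,\,\cdot\,]$. An operator is \emph{almost local at $y$} if it equals $\sum_{B\ni y}a_B$, with $a_B$ supported in $B$ and $\sup_B(1+\diam B)^m\|a_B\|<\infty$ for all $m$. A \emph{set of bounds} is a choice of upper bound for each seminorm.

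A \emph{generator} is a continuous map $\Phi:[0,1]\to\I$. Its \emph{evolution} is $\alpha=\alpha_1$, where $\partial_t\alpha_t=\alpha_t\circ\delta_{\Phi(t)}$ and $\alpha_0=\mathrm{id}$. Concatenating generators, after reparametrizing time, composes their evolutions.

We use the following standard consequences of Lieb--Robinson bounds \cite{KS,NSY,BMNS}. The constants do not depend on the dimensions of the $V_y$.
\begin{itemize}
\item[(L1)] Evolutions, and commutators with elements of $\I$, preserve $\I_A$ and almost locality, with bounds controlled by those of the data. Continuous or smooth dependence on parameters is preserved.
\item[(L2)] If the generator depends smoothly on a parameter, then $d\alpha=\delta_M\circ\alpha$ with $M=\int\alpha_t(d\Phi(t))\,dt$.
\item[(L3)] Among generators obeying fixed bounds, $\alpha(a)$ changes little if the generator changes little on a large neighbourhood of the support of $a$.
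\item[(L4)] For $g>0$ there is a rapidly decaying function $W_g$ with the following property. Let $H_s=K+sV$ be Hamiltonians on a finite system, with dynamics $\tau^s_t$, a simple ground state and gap at least $g$. Then the generator $\int W_g(t)\tau^s_t(V)\,dt$ transports the ground state. With or without a gap, its seminorms are bounded linearly in those of $V$, uniformly in the volume and in $K,V$ obeying fixed bounds, and its evolution converges as the volume grows.
\end{itemize}

\begin{definition}\label{def:phase}
An \emph{enlargement} of a system is a family of even isometries $V_y\to V'_y$ preserving the reference vectors. Two pure states are in the same \emph{phase} if, after enlargements, they differ by an evolution. A state $\xi$ is \emph{invertible} if $\xi\otimes\xi'$ is in the phase of $\omega_0$ for some $\xi'$. Invertible phases on $\Z^d$ form an abelian group $\Inv^f_d$ under stacking. Using spin systems throughout gives $\Inv^b_d$.
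\end{definition}

Adding ancillas is an enlargement, and every system can be enlarged so that each $V_y$ is a Fock space with the vacuum as reference vector. Moving degrees of freedom by a bounded distance does not change the phase.

\begin{remark}
This is the usual notion of phase, because smooth gapped paths of Hamiltonians give rise to evolutions \cite{BMNS,MO}. Every invertible state is a gapped ground state. Indeed, if $\xi\otimes\xi'=\omega_0\circ\alpha$, take the partial expectation of $\alpha^{-1}(N)$ in the state $\xi'$.
\end{remark}

\subsection{Creation parts}
Let $\pi_B$ project onto the vectors whose set of excited sites has $B$ as its smallest enclosing box, and let $0_B$ be the reference vector of $B$. For an even almost local operator $a$, put
\begin{equation}
a^\flat=\sum_B|\pi_Ba\Omega\rangle\langle0_B|,\qquad\text{so that}\qquad(a-\omega_0(a)-a^\flat)\,\Omega=0.
\end{equation}
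For an interaction, put $\varphi_B=\sum_{B'\supset B}\pi_B\Phi_{B'}\Omega$ and $(Q\Phi)_B=|\varphi_B\rangle\langle0_B|+|0_B\rangle\langle\varphi_B|$.

\begin{lemma}\label{lem:Q}
\begin{enumerate}
\item[(i)] $Q$ maps $\I_A$ continuously to itself. We have $\omega_0\circ\delta_{Q\Phi}=\omega_0\circ\delta_\Phi$, and $Q\Phi$ is determined by this functional.
\item[(ii)] If $Q\Phi=0$, then $\Phi$ can be rewritten, up to constants, as an interaction $(h_B)$ with $h_B\Omega=0$. In particular $\pm h_B\leqslant\|h_B\|N_B$.
\item[(iii)] If $a$ is even, almost local at $y$, and $a\Omega=0$, then $a=\sum_zc_zn_z$, where each $c_z$ is almost local at $y$, with seminorms decaying rapidly in $|z-y|$.
\end{enumerate}
The bounds in (ii) and (iii) are linear in those of the data.
\end{lemma}

\begin{proof}
The number of boxes of a given diameter containing a site is polynomial in the diameter, which gives continuity. The functional $\omega_0\circ\delta_\Phi$ depends only on the vectors $\varphi_B$. It also determines them, since $\langle\phi,\varphi_B\rangle=i\omega_0(\delta_\Phi(|0_B\rangle\langle\phi|))$ for even $\phi$ in the range of $\pi_B$. This proves (i).

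For (ii), take $h_B=\Phi_B-\omega_0(\Phi_B)-\Phi_B^\flat-(\Phi_B^\flat)^*$. The last two terms sum to $-Q\Phi=0$.

For (iii), write $a=\sum_Bt_B$ with $t_B=a_B-\omega_0(a_B)-a_B^\flat$. Since $t_B\Omega=0$, ordering the sites of $B$ gives $t_B=\sum_{z\in B}t_B\prod_{z'<z}(1-n_{z'})\,n_z$.
\end{proof}

\section{Perturbations and boundaries}\label{sec:pert}

We show that local closeness of states can be turned into an exact equivalence. Two states are \emph{$\varepsilon$-close at $y$} if their restrictions to the ball of radius $1/\varepsilon$ about $y$ differ in norm by at most $\varepsilon$. In this section a set of bounds is fixed. A quantity is \emph{small} if it tends to zero with $\varepsilon$, at a rate depending only on these bounds. An interaction or almost local operator is small if each of its seminorms is.

\subsection{Nearby states}
The gap argument below follows the method of \cite{BHM,MZ}.

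\begin{proposition}\label{prop:stab}
Stack a system with an ancillary system, and let $E$ be the partial expectation in the reference state of the latter. Let $\alpha_\theta$ be evolutions of the stack obeying the bounds, with $\theta$ in a probability space. Suppose that each $\omega_0\circ\alpha_\theta$ is $\varepsilon$-close to $\omega_0$ at every site. If $\varepsilon$ is small enough, then
\begin{equation}
H=\int E(\alpha_\theta(N))\,d\theta
\end{equation}
has exactly one even ground state. It equals $\omega_0\circ\beta$ for an evolution $\beta$ with small generator.
\end{proposition}

\begin{proof}
First fix $\alpha=\alpha_\theta$. Put $a_y=\alpha(n_y)$ and $a'_y=a_y-\omega_0(a_y)-a_y^\flat$. The norm $\|\pi_Ba_y\Omega\|$ is at most $\sqrt\varepsilon$, and it decays rapidly with the diameter of $B\cup\{y\}$. Hence $a_y-a'_y$ is small. Therefore
\begin{equation}
\alpha(N)=K+V,\qquad K=\sum_ya_y'^{\,*}a'_y,\qquad V\text{ small}.
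\end{equation}

We claim that $K\geqslant cN$ on vectors with finitely many excited sites, with $c>0$ depending only on the bounds. The number $\omega_0(\alpha^{-1}(n_y))$ is small, by closeness. The same decomposition and Lemma \ref{lem:Q}(iii) therefore give $\alpha^{-1}(n_y)=\sum_zc_{yz}n_z$ up to a small operator. Applying $\alpha$, we obtain
\begin{equation}
n_y=\sum_z\alpha(c_{yz})\,a'_z+e_y,
\end{equation}
where $e_y$ is small and $e_y\Omega=0$. Apply Lemma \ref{lem:Q}(iii) to $e_y$. For a vector $v$ as above, we get
\begin{equation}
\|n_yv\|\leqslant\sum_zw(|y-z|)\big(\|a'_zv\|+\eta\|n_zv\|\big),
\end{equation}
with $w$ rapidly decaying and $\eta$ small. Taking $\ell^2$ norms in $y$ proves the claim. Applying $E$ and averaging over $\theta$ preserve these properties. From now on $H=K+V$, where $K\Omega=0$, $K\geqslant cN$, and $V$ is small.

Compress $K$ and $V$ to a finite box by taking the expectation in $\omega_0$ outside it. Let $\beta_s$ be the evolution in (L4) for $K+sV$, with $g=c/4$. Then $W_s=\beta_s(K+sV)-K$ is small. As long as the gap has stayed at least $c/4$, the reference vector is an eigenvector of $K+W_s$, so $QW_s=0$. By Lemma \ref{lem:Q}(ii), $W_s\geqslant-\frac c2N$ after subtracting its reference expectation. The gap is then at least $c/2$. By continuity this holds for all $s\in[0,1]$.

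Letting the box grow, we obtain an evolution $\beta$ with small generator such that, up to constants,
\begin{equation}
\beta(H)=\sum_Bh_B\geqslant\tfrac c2N,\qquad h_B\Omega=0.
\end{equation}
Thus $\omega_0$ is a ground state of $\beta(H)$. It remains to show that any even ground state $\omega$ of $\beta(H)$ equals $\omega_0$.

Let $\Gamma_R$ be the cube of radius $R$ about the origin. Put $s_R=\sum_{B\subset\Gamma_R}\omega(h_B)$ and $e_R=\sum_B\|h_B\|\,\omega(N_B)$, the latter sum running over boxes that meet both $\Gamma_R$ and its complement. Resetting $\Gamma_R$ to the reference state cannot lower the energy, so $s_R\leqslant2e_R$. Resetting the complement gives a state with finitely many excited sites, so $\frac c2\omega(N_{\Gamma_R})\leqslant s_R+e_R$. Hence
\begin{equation}
\omega(N_{\Gamma_R})\leqslant\sum_yw'\big(\big||y|-R\big|\big)\,\omega(n_y)
\end{equation}
with $w'$ rapidly decaying. Multiply by $(R_0+R)^{-D-2}$ and sum over $R\geqslant0$. This gives
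\begin{equation}
\sum_y\frac{\omega(n_y)}{(R_0+|y|)^{D+1}}\leqslant C\sum_y\frac{\omega(n_y)}{(R_0+|y|)^{D+2}},
\end{equation}
with $C$ independent of $R_0\geqslant1$. Taking $R_0>C$ shows that every $\omega(n_y)$ vanishes.
\end{proof}

\begin{remark}\label{rem:nat}
The generator of $\beta$ is built from the operators $\alpha_\theta(n_y)$ by creation parts, products, averages and the formula in (L4). It is therefore covariant under on-site unitaries fixing the reference vectors. Suppose the data also depend almost locally on classical variables placed on the lattice. Then so does this generator: perform the same operations in the algebra where those variables are central observables.
\end{remark}

\subsection{The boundary of a loop}
Let $D=d+1$. A system on the slab $|y_D|\leqslant T$ is also a system on $\Z^d$, with columns as sites. We call $y_D<0$ and $y_D\geqslant0$ its lower and upper halves.

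\begin{lemma}\label{lem:cut}
Let $\Theta,\Theta'$ be states on a slab, obtained from $\omega_0$ by generators obeying the bounds. Suppose they are $\varepsilon$-close to $\omega_0$ at the sites with $y_D=0$, and $\varepsilon$-close to each other in the lower half. For $\varepsilon$ small enough, independently of $T$, the following hold.
\begin{enumerate}
\item[(i)] There is an evolution $\beta$ of the same system, with small generator, such that $\Theta\circ\beta=\Psi_-\otimes\Psi_+$ is a product between the halves.
\item[(ii)] If also $\Theta'\circ\beta'=\Psi'_-\otimes\Psi'_+$, then $\Psi_-$ and $\Psi'_-$ are in the same $d$-dimensional phase. This holds for any such $\beta,\beta'$ with small generators.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Theta=\omega_0\circ\kappa$ and $\Theta'=\omega_0\circ\kappa'$. Take three copies of the system in the state $\Theta\otimes\Theta\otimes\Theta'$. Let $\sigma$ exchange the upper halves of copies $1,2$ and the lower halves of copies $1,3$. The hypotheses imply that this state is close to its image under $\sigma$ at every site.

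Put $\rho=\kappa\otimes\kappa\otimes\kappa'$. Apply Proposition \ref{prop:stab} to $\rho\sigma\rho^{-1}$, with copies $2,3$ as ancillas. After conjugating back by $\kappa$, the Hamiltonian is $H_++H'_-$ up to constants. Here $H_+$ is the expectation of $\kappa^{-1}(N)$ in $\Theta$ over the lower half, and $H'_-$ is the expectation of $\kappa'^{-1}(N)$ in $\Theta'$ over the upper half.

So $H_++H'_-$ has a unique even ground state, obtained from $\Theta$ by an evolution with small generator. The two summands act on different halves, so a product of their ground states is a ground state of the sum. Taking $\Theta'=\Theta$ proves (i).

For (ii), apply the construction to $\Theta\circ\beta$ and $\Theta'\circ\beta'$. All terms of $H_++H'_-$ are positive and have zero expectation in $\Psi'_-\otimes\Psi_+$. This state is therefore the ground state, and it is in the trivial phase. So is $\Psi_-\otimes\Psi_+$.
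\end{proof}

A \emph{loop} is a generator whose evolution fixes $\omega_0$. Given a loop $\Phi$ on $\Z^{d+1}$, let $\Theta_T$ be the state obtained from $\omega_0$ using only the terms inside the slab. By (L3), it approaches $\omega_0$ near $y_D=0$ as $T\to\infty$. For large $T$, Lemma \ref{lem:cut} therefore defines an invertible phase
\begin{equation}
\partial\Phi=[\Psi_-],
\end{equation}
which is bosonic if $\Phi$ is. We suppress $T$ from the notation. Equalities between boundaries are asserted for all sufficiently large $T$.

\begin{proposition}\label{prop:bdry}
The boundary is additive under stacking and commutes with $F$ and with enlargements. For each set of bounds there is a neighbourhood of zero in $\I$ such that two loops obeying the bounds, and differing by a generator with values in that neighbourhood, have the same boundary. In particular, $\partial$ is constant along continuous paths of loops. Every invertible phase is a boundary.
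\end{proposition}

\begin{proof}
All but the last statement follow from Lemma \ref{lem:cut}(ii) and (L3). For the last we use Kitaev's pump. Let $\xi\otimes\xi'=\omega_0\circ\kappa$, and place copies $L_i,R_i$ of the two systems on the layer $y_D=i$. Run $\kappa$ on every pair $(L_i,R_i)$. Then run $\kappa^{-1}$ on every pair $(L_{i+1},R_i)$, assigning its terms to boxes of height two. This is a loop. The state $\Theta_T$ consists of $\xi$ on the bottom layer, $\xi'$ on the top layer, and the reference state elsewhere.
\end{proof}

\section{Bosonization}\label{sec:bos}

Let $\psi$ be a state of a spin system on $\Z^D$. A \emph{preparation} of $\psi$ is a generator on that system stacked with finitely many fermion modes per site, whose evolution takes $\omega_0$ to $\psi\otimes\omega_0$. A fermionic loop is the case where the spin system is empty. The goal of this section is the following result.

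\begin{proposition}\label{prop:bos}
Let $\Phi$ be a preparation of $\psi$. There are a power of two $n'$ and a generator $\Phi^b$ on a spin system that takes $\omega_0$ to an enlargement of $\psi^{\otimes n'}$. If $\Phi$ is a fermionic loop on $\Z^{d+1}$, then $\Phi^b$ is a loop and $F(\partial\Phi^b)=n'\,\partial\Phi$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose $F[\psi]=0$. Prepare an enlargement of $\psi$ on Fock spaces, and transfer it to a separate copy of the spin system by on-site even unitaries. This is a preparation of $\psi$, so $n'[\psi]=0$ in $\Inv^b_d$. For the cokernel, write a fermionic phase as $\partial\Phi$ by Proposition \ref{prop:bdry}. Its $n'$-fold multiple is $F(\partial\Phi^b)$.
\end{proof}

\subsection{Covariant families}
Let $\Delta^I$ be a simplex with ordered vertex set $I$. Let $\mathcal P_n(I)$ be the space of preparations of $\psi^{\otimes n}$ in which each fermion mode carries a label $v\in I$. We consider only compact families in this space, and allow further modes to be added.

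A \emph{gauge field} $u$ assigns a sign to each edge. A gauge transformation $\lambda\in\{\pm1\}^I$ sends $u_{vw}$ to $\lambda_vu_{vw}\lambda_w$ and multiplies the modes labelled $v$ by $\lambda_v$. Constant $\lambda$ act trivially on both gauge fields and preparations, since interactions are even.

The next proof adapts Serre's argument for realizing torsion classes by projective bundles \cite[Th\'eor\`eme 1.6]{Gro}.

\begin{lemma}\label{lem:cov}
For some power of two $n$, there are continuous maps $\Pi_u:\Delta^I\to\mathcal P_n(I)$, one for each standard simplex of dimension at most $D$ and each gauge field on it, with the following properties.
\begin{enumerate}
\item[(i)] They are compatible with restriction to faces.
\item[(ii)] $\Pi_{u^\lambda}=\lambda(\Pi_u)$.
\item[(iii)] At barycentric coordinates $(t_v)$, the generator $\Pi_1$ is $\Phi^{\otimes n}$ with each mode $f$ placed in the linear combination $\sum_v\sqrt{t_v}\,f_v$ of its labelled copies.
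\end{enumerate}
\end{lemma}

\begin{proof}
Concatenation with $\Phi^{\otimes n}$ identifies $\mathcal P_n(I)$, up to homotopy, with the space of loops on the same system. This is an $H$-space, so its components have abelian homotopy groups and no action of $\pi_1$. On-site unitaries of the fermion modes are homotopic to the identity. Hence these groups are independent of $I$, and gauge transformations act trivially on them.

The stack of $r$ copies of a loop is homotopic to the concatenation of the $r$ copies, each acting on its own factor. These copies are conjugate by on-site even unitaries fixing the reference vectors, and such unitaries form a connected group. So on homotopy groups, the stacking map $\mathcal P_n\to\mathcal P_{rn}$ is $r$ times a homomorphism.

Conditions (ii) and (iii) define $\Pi_u$ whenever $u$ is gauge equivalent to $1$. This includes all vertices and edges. Suppose that $\Pi$ is defined in dimensions below $k$, where $k\geqslant2$. The obstruction to extending $\Pi_u$ over $\Delta^k$ lies in $G=\pi_{k-1}\mathcal P_n$ and depends only on the gauge class of $u$.

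Gauge classes on $\Delta^k$ are the $\Z/2$-valued $2$-cocycles on $\Delta^k$. These are the $k$-simplices of the standard simplicial model of $K(\Z/2,2)$. By the homotopy addition theorem, the obstruction is a cocycle. It vanishes on the base point, so it defines a class in $\widetilde H^k(K(\Z/2,2);G)$.

The reduced integral homology groups of $K(\Z/2,2)$ are finite $2$-groups. The class is therefore killed by a power of two $r$. Replace $\Pi$ by its $r$-fold stack. The obstruction becomes the coboundary of a cochain vanishing on the base point. We remove it by modifying $\Pi$ inside the $(k-1)$-simplices with nonzero flux, and then extend over $\Delta^k$.

Make each choice for one representative of a gauge class, and transport it by (ii). This is consistent because the stabilizer of $u$ consists of the constants.
\end{proof}

\subsection{Classical gauge fields}
Take a periodic triangulation of $\R^D$ with ordered simplices and vertex set $L\Z^D$, where $L$ is large. A gauge field $u$ on it gives a preparation $\Pi_u(x)$ at each $x\in\R^D$. Let $x_B$ be a corner of the box $B$, and define
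\begin{equation}
\Phi^L_{u,B}=\begin{cases}\Pi_u(x_B)_B,&\diam B\leqslant L,\\0,&\text{otherwise}.\end{cases}
\end{equation}
At a site $y$, this generator uses only labels $v$ within distance $2L$ of $y$. It obeys bounds independent of $L$ and $u$, because finitely many compact families occur. It is also gauge covariant. Let $\alpha_u$ be its evolution.

The map $x\mapsto\Pi_u(x)$ is uniformly continuous on the scale $L$. By (L3), the state $\omega_0\circ\alpha_u$ is $\varepsilon$-close to $\psi^{\otimes n}\otimes\omega_0$ at every site, with $\varepsilon\to0$ as $L\to\infty$, uniformly in $u$.

Let $\kappa$ be the evolution of $\Phi^{\otimes n}$, placed at each site on the modes of one chosen label. Apply Proposition \ref{prop:stab} to the evolutions $\alpha_u\lambda\kappa^{-1}\lambda$, averaged over all gauge transformations $\lambda$. The state $(\psi^{\otimes n}\otimes\omega_0)\circ\alpha_u^{-1}$ has zero energy, so it is the ground state. We obtain $\beta_u$ such that $\gamma_u=\beta_u\circ\alpha_u$ satisfies
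\begin{equation}\label{eq:exact}
\omega_0\circ\gamma_u=\psi^{\otimes n}\otimes\omega_0\qquad\text{for every }u.
\end{equation}
By Remark \ref{rem:nat}, the generator of $\gamma_u$ is covariant and depends almost locally on $u$. Averaging over the gauge group makes each of its terms covariant.

Suppose now that $\Phi$ is a loop. Let $\Phi^{\rm st}$ be $\Phi^{\otimes n}$ with the modes at each site $y$ placed as in Lemma \ref{lem:cov}(iii), using the barycentric coordinates of $y$. This is an on-site conjugate of an enlargement of $\Phi^{\otimes n}$. As $L\to\infty$, both $\Phi^L_1-\Phi^{\rm st}$ and the generator of $\beta_1$ tend to zero in $\I$. By Proposition \ref{prop:bdry}, we may fix $L$ so that
\begin{equation}\label{eq:flat}
\text{the loop generating }\gamma_1\text{ has boundary }n\,\partial\Phi.
\end{equation}

\subsection{Quantum gauge fields}
We call the degrees of freedom used so far \emph{matter}. For each edge $e=\{v,w\}$, add one fermion mode labelled $v$ and one labelled $w$. Choose a Majorana operator $c_e$ of the first and $c'_e$ of the second, and put $\hat u_e=ic_ec'_e$. These operators commute with each other and with the matter, and $\hat u_e^2=1$.

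Substituting $\hat u$ for $u$ in the generator of $\gamma_u$ gives an evolution $\gamma$. By covariance, each term of its generator commutes with the parity $P_v$ of all modes labelled $v$. Move those modes to the site $v$ and restrict to $P_v=1$. The result is an evolution of a spin system.

We must still control its action on the gauge field. Write $u^e$ for $u$ with the sign on $e$ reversed. The equation of motion gives $\gamma(c_e)=c_eW_e(\hat u)$, where $W_e(u)$ is an even unitary of the matter. It is almost local near $e$, in its dependence on $u$ as well, uniformly in $e$.

Since $c_e$ supercommutes with the matter, conjugation by $W_e(u)$ equals $\gamma_{u^e}\gamma_u^{-1}$. By \eqref{eq:exact}, this automorphism fixes $\omega_0$. Hence
\begin{equation}
W_e(u)\,\Omega=\chi_e(u)\,\Omega,\qquad\chi_e(u)\in U(1).
\end{equation}
The Majorana relations give
\begin{equation}\label{eq:cocycle}
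\chi_e(u)\chi_e(u^e)=1,\qquad\chi_e(u^f)\chi_f(u)=\chi_f(u^e)\chi_e(u).
\end{equation}
Since $\gamma$ commutes with conjugation by each $P_v$, the functions $\chi_e$ are gauge invariant.

\begin{lemma}\label{lem:dyadic}
There are an integer $a\geqslant0$ and real gauge invariant functions $\bar\phi_f(u)$, uniformly almost local near $f$, such that
\begin{equation}
\chi_e(u)^{2^a}=\exp\big(2\pi i\,2^a\Delta_e\bar\phi(u)\big),\qquad\Delta_e\bar\phi(u)=\sum_f\big(\bar\phi_f(u^e)-\bar\phi_f(u)\big).
\end{equation}
\end{lemma}

\begin{proof}
Outside a fixed distance from $e$, the gauge field changes $\chi_e$ by less than $1$. Choosing a branch of the logarithm for each configuration inside that distance, we obtain uniformly almost local real functions $\ell_e$ with $\chi_e=e^{2\pi i\ell_e}$.

Order the edges. Let $u^{<f}$ agree with $u$ on the edges before $f$ and equal $1$ on the others. Put $\phi_f(u)=\ell_f(u^{<f})$ if $u_f=-1$, and $\phi_f(u)=0$ otherwise. If $u$ has finitely many negative edges, \eqref{eq:cocycle} gives $\chi_e(u)=e^{2\pi i\Delta_e\phi(u)}$. By continuity this holds for every $u$.

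Let $\bar\phi_f$ be the average of $\phi_f$ over the gauge group. Since $\chi_e$ is gauge invariant, the function
\begin{equation}
\lambda\longmapsto\Delta_e\phi(u^\lambda)-\Delta_e\phi(u)
\end{equation}
is integer valued. It is also uniformly almost local near $e$. It therefore depends on at most $a$ of the signs $\lambda_v$, for some $a$ independent of $e$ and $u$. Its average $\Delta_e\bar\phi(u)-\Delta_e\phi(u)$ lies in $2^{-a}\Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bos}]
Couple $2^a$ copies of the matter to the same gauge field. This replaces $\chi_e$ by $\chi_e^{2^a}$. Compose with the evolution generated by $-2\pi2^a\sum_f\bar\phi_f(\hat u)$, and call the result $\Gamma$. All terms of its generator commute with every $P_v$, and Lemma \ref{lem:dyadic} shows that its phases $\chi_e$ equal $1$.

The edge algebra is generated by the $c_e$, the $\hat u_e$, and the two remaining Majorana operators on each edge, which $\Gamma$ fixes. Together with \eqref{eq:exact}, this gives
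\begin{equation}\label{eq:all}
(\sigma\otimes\omega_0)\circ\Gamma=\sigma\otimes\psi^{\otimes n'}\otimes\omega_0,\qquad n'=2^an,
\end{equation}
for every state $\sigma$ of the edge modes. Take $\sigma$ to be their vacuum and restrict to $P_v=1$. This gives $\Phi^b$.

Suppose that $\Phi$ is a loop. By Proposition \ref{prop:bdry}, we may compute $F(\partial\Phi^b)$ from $\Gamma$ before restricting to $P_v=1$. We may also undo the displacement of the modes. That displacement is a circuit joined to the identity through circuits fixing $\omega_0$.

Let $S_s$, $s\in[0,1]$, be a path of products of even two-mode gates, one on each edge, with $S_0=\mathrm{id}$ and $\omega_0(S_1(\hat u_e))=1$. By \eqref{eq:all}, the evolutions $S_s\Gamma S_s^{-1}$ come from a continuous path of loops. At $s=1$, every truncation of the generator acts on $\omega_0$ as the same terms evaluated at $u=1$. By Lemma \ref{lem:cut}(ii), the boundary is that of $2^a$ copies of the loop generating $\gamma_1$. The assignment of terms to boxes is immaterial, since two assignments are joined by a linear path of loops. Now \eqref{eq:flat} gives $F(\partial\Phi^b)=n'\,\partial\Phi$.
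\end{proof}

\section{The higher Berry class}\label{sec:berry}

In this section all sites of $\Z^d$ carry Fock spaces. Countably many modes are available, and a state may differ from the vacuum on only boundedly many of them per site.

\subsection{Families of states}
Let $A_j=\Z^j\times\{0\}\subset\Z^d$. A \emph{family localized near $A_j$} over a manifold $X$ is a collection of pure states $\omega_x$ such that, locally on $X$, a fixed finite set of modes per site is used and
\begin{equation}\label{eq:family}
d\omega_x=\omega_x\circ\delta_{G_x}
\end{equation}
for a smooth $\I_{A_j}$-valued one-form $G$. For $j=d$ we simply say \emph{family}. States in the same phase are joined by a family, since the evolution of $s\Phi$ is smooth in $s$.

Families form a sheaf on manifolds. By \cite[Proposition 2.17]{MW}, there is a based space $\mathcal E$ with the following property. For closed $X_0\subset X$, homotopy classes of maps $(X,X_0)\to(\mathcal E,\omega_0)$ correspond naturally to concordance classes of families equal to $\omega_0$ near $X_0$.

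Let $\mathcal E_0$ be the component of $\omega_0$. Modes can be rearranged by paths of on-site unitaries fixing $\omega_0$, so any two compact families can be moved to disjoint modes and stacked. It follows that $\pi_1\mathcal E_0$ is abelian and acts trivially on based homotopy classes of maps from finite complexes. We need not distinguish based and free classes.

\begin{proposition}\label{prop:berry}
For finite connected based complexes $Y$, there is a natural map
\begin{equation}
b:[\Sigma^dY,\mathcal E_0]\longrightarrow H^2(Y;\Z)
\end{equation}
that is additive under stacking.
\end{proposition}

\begin{proof}
Replace $Y$ by an open manifold of the same homotopy type. A class gives a family over $Y\times\R^d$ equal to $\omega_0$ near $|t|\geqslant1$, where $t\in\R^d$. We remove one parameter and one lattice direction at a time.

Consider such a family over $Y\times\R^j$, localized near $A_j$. Equation \eqref{eq:family} is linear in $G$. A partition of unity therefore gives a global $G$ vanishing near $|t|\geqslant1$. Write $x$ for the parameters other than $t_j$, and let $\Phi(x,t_j)$ be the $dt_j$ component of $G$. Its evolution $\alpha_x$ over $-1\leqslant t_j\leqslant1$ fixes $\omega_0$. Let $\alpha_x^+$ be the evolution obtained by keeping the terms inside $y_j\geqslant0$.

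By (L2), we have $d\alpha=\delta_M\circ\alpha$ and $d\alpha^+=\delta_{M^+}\circ\alpha^+$. Let $A_j^\pm$ be the two closed halves of $A_j$. Then $M^+$ takes values in $\I_{A_j^+}$. By (L1) and Duhamel's formula, $M-M^+$ is represented by a form with values in $\I_{A_j^-}$. Since $\omega_0\circ\delta_M=0$, Lemma \ref{lem:Q}(i) shows that
\begin{equation}
QM^+=-Q(M-M^+)\quad\text{takes values in}\quad\I_{A_j^+}\cap\I_{A_j^-}=\I_{A_{j-1}}.
\end{equation}
Thus $\omega_0\circ\alpha^+_x$ is a family over $Y\times\R^{j-1}$ localized near $A_{j-1}$, with one-form $(\alpha^+)^{-1}(QM^+)$. The construction applies to concordances as well. The choices of $G$ form a convex set, so the resulting concordance class is well defined.

After $d$ steps, we have a family over $Y$ localized near the origin. Its one-form is a norm convergent sum of local operators. The states are therefore vector states in a single irreducible representation and define a line bundle over $Y$. Let $b$ be its first Chern class. Every step commutes with pullback and stacking, and stacking tensors the line bundles.
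\end{proof}

\subsection{Free fermions}
Let $p$ be a smooth projector-valued function on the Brillouin torus $T^d$. Fix a constant reference projector $p_0$, and regard the modes in its range as holes. The quasi-free state $\omega_p$ then satisfies $\omega_{p_0}=\omega_0$.

Direct sums correspond to stacking. Smooth families of projectors give families of states, generated by the second quantization of the parallel transport $[dp,p]$. In particular $\omega_p$ is invertible, because $p\oplus(1-p)$ is homotopic to $p_0\oplus(1-p_0)$.

\begin{proposition}\label{prop:free}
Let $p$ be a smooth projector on $T^d\times S^{d+2}$, equal to $p_0$ over the base point of the sphere. With a sign depending only on $d$,
\begin{equation}
b(\omega_p)=\pm\int_{T^d\times S^{d+2}}\operatorname{ch}(p).
\end{equation}
\end{proposition}

\begin{proof}
Both sides are homomorphisms on $\widetilde K(T^d_+\wedge S^{d+2})$. Both vanish if $p$ is independent of some momentum $k_i$. For $b$, the reason is that the system then consists of decoupled layers in direction $i$. We can perform the earlier steps of Proposition \ref{prop:berry} layer by layer, and step $i$ gives the constant family.

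The quotient of the $K$-group by these classes is $\Z$, and the integral identifies it with $\Z$. So $b$ is an integer multiple of the integral. It suffices to find one free family with $b=\pm1$.

Let $q_0$ be the family of rank one projectors on $\C^2$ of degree one over $S^2$, placed at the origin. Its line bundle has Chern number $\pm1$. Suppose $q_{j-1}$ is a based free family over $S^{j+1}$, supported on $A_{j-1}$ and translation invariant along it. Choose an inverse $q'$ in $K$-theory, together with a based homotopy from the reference projector to $q_{j-1}\oplus q'$.

Use this homotopy in the pump of Proposition \ref{prop:bdry}, with layers stacked in direction $j$. This gives a based free family $q_j$ over $S^{j+2}$, translation invariant along $A_j$. One step of Proposition \ref{prop:berry} returns $q_{j-1}$ on the boundary layer. Hence $b(q_d)=\pm1$.
\end{proof}

\section{An index for invertible states}\label{sec:index}

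Let $d=4k-2$ and $Y=S^1\cup_{j_d}e^2$. Both $H^2(Y;\Z)$ and $\widetilde K(\Sigma^dY)$ are cyclic of order $j_d$, generated by pullback along the collapse $Y\to S^2$.

\subsection{Permutation bundles}
Let $\mathcal B$ be the manifold of unordered orthonormal $n$-frames in $\R^m$, with $n\geqslant5$ and $m-n$ large. Its fundamental group is the symmetric group $\Sigma_n$. The span of a frame defines a map $\pi$ from $\mathcal B$ to the Grassmannian $\operatorname{Gr}_n(\C^m)$.

Let $\mathcal B^+$ be the plus construction with respect to the alternating group. Every map from $\mathcal B$ to a connected space with abelian fundamental group extends to $\mathcal B^+$, uniquely up to homotopy \cite[\S IV.1]{Wei}. We denote the extension by a superscript $+$.

We use two classical results.
\begin{itemize}
\item[(T1)] The colimit of the spaces $\mathcal B^+$ is the identity component of $\Omega^\infty S^\infty$. Under this identification, $\pi^+$ represents the unit map from stable cohomotopy to $K$-theory \cite{BP,Seg,Qui}.
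\item[(T2)] The stable stem $\pi^s_{4k-1}$ contains an element of order $j_d$ whose complex $e$-invariant has order $j_d$. Any extension of it to a stable map $\Sigma^dY\to S^0$ pulls the unit back to a generator of $\widetilde K(\Sigma^dY)$ \cite[Theorems 1.5, 1.6 and \S\S7, 12]{Ada}.
\end{itemize}
By compactness, we may fix $n$, $m$ and a map $x:\Sigma^dY\to\mathcal B^+$ such that $\pi^+\circ x$ generates $\widetilde K(\Sigma^dY)$.

Let $\xi$ be an invertible state using the modes $\C^r$ at each site, and let $\xi'$ be an inverse. For a frame $(v_1,\dots,v_n)$, place one copy of $\xi$ on each subspace $\C^r\otimes v_i$ of $\C^r\otimes\C^m$, with the vacuum on the remaining modes. Since $\xi$ is even, the result does not depend on the order of the frame. It is a family over $\mathcal B$, generated by on-site rotations. Stacking it with the constant state $\xi'^{\otimes n}$ gives a map $f_\xi:\mathcal B\to\mathcal E_0$.

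\begin{definition}
The \emph{index} of $\xi$ is $\ind(\xi)=b(f_\xi^+\circ x)\in H^2(Y;\Z)=\Z/j_d$.
\end{definition}

\begin{proposition}\label{prop:ind}
The index defines a homomorphism $\Inv^f_d\to\Z/j_d$. For a Chern insulator, $\ind(\omega_p)$ equals $\int_{T^d}\operatorname{ch}(p)$ times a fixed unit of $\Z/j_d$.
\end{proposition}

\begin{proof}
A smooth path of states $\xi_s$ gives a concordance of the families $f_{\xi_s}$, by running its generator on each of the $n$ copies. Changing $\xi'$ within its phase, or adding vacuum modes, also gives a concordance. So the index depends only on the phase.

Up to a rearrangement of modes, $f_{\xi\otimes\zeta}$ is the stack of $f_\xi$ and $f_\zeta$. By uniqueness of extensions, the same holds on $\mathcal B^+$. Additivity follows from Proposition \ref{prop:berry}.

For $\xi=\omega_p$, the family depends only on the span of the frame. In fact $f_\xi=g\circ\pi$, where $g:\operatorname{Gr}_n(\C^m)\to\mathcal E_0$ sends the subspace with projector $q$ to the quasi-free state of
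\begin{equation}
p\otimes q+p_0\otimes(1-q),
\end{equation}
stacked with $\omega_{1-p}^{\otimes n}$. Hence $f^+_\xi\simeq g\circ\pi^+$.

Pull this family back along a map $S^{d+2}\to\operatorname{Gr}_n(\C^m)$ representing $z\in\widetilde K(S^{d+2})=\Z$. Its $K$-class is $([p]-[p_0])\otimes z$. By Proposition \ref{prop:free}, its Berry class is $\pm z\int\operatorname{ch}(p)$. The class $\pi^+\circ x$ is pulled back from such a $z$, with $z$ prime to $j_d$. Naturality of $b$ gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Since $d$ is even, the Bott class on $S^d$ pulls back to a projector $p$ on $T^d$ with $\int\operatorname{ch}(p)=1$. By Theorem \ref{thm:A}, there is an invertible state $\Psi$ of a spin system with $F[\Psi]=2^a[\omega_p]$ for some $a$. Since $j_d$ is odd, Proposition \ref{prop:ind} shows that $\ind(\Psi)$ generates $\Z/j_d$.
\end{proof}

\subsection{Comparison with the conjectured classification}
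The cobordism conjecture identifies $\Inv^b_d$ and $\Inv^f_d$ with the degree $d+2$ groups of the Anderson duals of oriented and spin bordism \cite{FH}. These bordism theories agree after inverting $2$, and Theorem \ref{thm:A} proves the corresponding statement on the lattice. For $d=4k-2$, the conjecture predicts a free summand whose rank is the number of partitions of $k$. Theorem \ref{thm:B} detects only a finite quotient. We have not shown that $\Psi$ has infinite order.

The stabilizer spectrum of \cite{GS} is $2$-local and is a generalized Eilenberg--MacLane spectrum. The phases found here have odd-primary invariants and lie in dimensions where its groups vanish. They are detected by the homotopical nontriviality of permuting identical copies, a phenomenon that cannot occur for a strictly commutative stacking operation.

\end{document}
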